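\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\dist}{\operatorname{dist}}

\title{Smoothness Parameter of Whitney Extension:\\ Exact Dependence on the Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study when a family of Taylor polynomials of degree $p\ge 2$ comes from one function on $\R^n$ with a $\nu$-H\"older continuous $p$-th derivative. The pairwise inequalities between regularized Taylor models, which underlie tensor methods, are sufficient for this up to a factor in the H\"older constant. We prove that the smallest such factor has the exact order $n^{(p+\nu-2)/2}$. This determines the growth of the constant in Whitney's extension theorem with the dimension. For $N$ points, the factor is $O((\ln N)^{(p+\nu)/2})$ in every dimension. Hence, on nonconvex problems, the pairwise inequalities describe the possible runs of any deterministic method up to a polylogarithmic change of the H\"older constant. In contrast, no conditions involving a bounded number of points characterize interpolable data up to a constant factor, even for convex functions.
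\end{abstract}

\section{Introduction}

The cubic Newton method \cite{NP} and the \emph{tensor methods} that followed it \cite{BGMST,Nes,GN} rest on one estimate. If the $p$-th derivative of a function $F$ is $\nu$-H\"older continuous, and $P_a$ is the Taylor polynomial of $F$ of degree $p$ at a point $a$, then
\begin{equation}\label{eq:models}
P_a(x)-M\|x-a\|^{p+\nu}\ \le\ F(x)\ \le\ P_a(x)+M\|x-a\|^{p+\nu},
\end{equation}
where $M$ is proportional to the H\"older constant. Rodomanov and Nesterov \cite{RN} showed that the power of the Euclidean norm in \eqref{eq:models} itself has a H\"older continuous $p$-th derivative, with an explicit constant independent of the dimension. Thus, the lower and upper models belong to the class of functions that they are used to describe.

It is natural to ask how complete this description is. A method observes only a family of Taylor polynomials, and, by \eqref{eq:models}, every lower model of this family lies below every upper model. Suppose that we are given polynomials with this property. Do they come from one smooth function, and how large must its H\"older constant be?

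The answer matters on both sides of complexity theory. Upper bounds are derived from inequalities such as \eqref{eq:models}. Lower bounds require an actual function, whose derivatives are controlled at every point of a space of very large dimension (see, for example, \cite{ASS,CDHS,Bai}). Moreover, \emph{performance estimation} \cite{DT,THG}, which finds the worst case of a method by optimizing over the answers of the oracle, is exact only if we know which answers can be interpolated.

For $p=1$, the question is settled. Pairwise conditions are sufficient, with no dependence on the dimension. See \cite{Wells,LG,ALM} for Lipschitz gradients, \cite{AM} for H\"older gradients, and \cite{THG} for the convex interpolation conditions used in optimization.

For $p\ge2$, much less is known. The extension theorem of Whitney and Glaeser \cite{Whitney,Glaeser} provides an interpolating function, but its classical proof \cite{Stein} loses a factor that is exponential in the dimension $n$. Chang \cite{Chang} reduced this loss to a polynomial one: for the space $C^m$, with a norm based on partial derivatives, he constructed a linear extension operator of norm $O(n^{5m/2})$. Some loss is unavoidable, as was shown by Wells \cite{Wells} for Lipschitz Hessians. A closely related obstruction was found by Nemirovskii and Semenov \cite{NS}. Exact interpolation conditions for second-order methods have been obtained for functions of one variable \cite{RBHG}. To our knowledge, the correct order of growth in $n$ has not been determined for any $p\ge2$.

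We determine it for all $p\ge2$ and $0<\nu\le1$. The optimal factor is of order
$$
n^{(p+\nu-2)/2}.
$$
For example, it is of order $\sqrt n$ for functions with Lipschitz Hessian, and of order $n$ for functions with Lipschitz third derivative. In words, two orders of smoothness are free, and each further order costs $\sqrt n$.

The main difficulty is in obtaining the two free orders. For scalar data, they are provided by the regularization of Lasry and Lions \cite{LL} or by Ilmanen's lemma (see \cite{Bernard}). These tools do not commute with adding a quadratic function, while we must work relative to polynomials that are arbitrarily large and change from point to point. Our main new ingredient is a dimension-free version of Ilmanen's lemma in this setting. Its proof uses Perron's method and the averaging of two translates, familiar from the regularity theory of convex envelopes. The other ingredients are adaptations of known ideas: Gaussian smoothing (as in \cite{DBW,BJLLS}), Whitney's dyadic gluing, the symmetrization argument of \cite{NS} for the lower bound, and random partitions in the spirit of Lee and Naor \cite{LN} for finite sets.

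The paper has the following structure. In Section~\ref{sec:notation}, we define the quantities under study and recall some standard facts.

In Section~\ref{sec:envelopes}, we examine envelopes of regularized models and prove the dimension-free estimate for second differences (Theorem~\ref{th:perron}). In Section~\ref{sec:scale}, we pass to higher derivatives at one fixed scale, and in Section~\ref{sec:gluing} we join different scales together.

Section~\ref{sec:main} contains the lower bound (Theorem~\ref{th:lower}) and our main result (Theorem~\ref{th:main}). In Section~\ref{sec:finite}, we replace the dimension with the logarithm of the number of points (Theorem~\ref{th:finite}) and derive the consequences for worst-case analysis.

\section{Notation and Generalities}\label{sec:notation}

We fix an integer $p\ge2$ and a real $\nu\in\,]0,1]$, and put
$$
q:=p+\nu,\qquad \Pi:=\prod_{i=1}^p(\nu+i).
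$$
The letters $C$ and $c$ denote positive constants that depend only on $q$ and may change from line to line. In particular, they never depend on the dimension.

The space $\R^n$ carries the standard Euclidean norm. For a symmetric $k$-linear form $L$, we set $\|L\|:=\max_{\|h\|=1}|L[h]^k|$. This coincides with the usual norm of a multilinear form \cite[Appendix~1]{NN}. For $F\in C^p(\R^n)$, its \emph{smoothness parameter} is
$$
[F]:=\sup_{x\ne y}\frac{\|D^pF(x)-D^pF(y)\|}{\|x-y\|^\nu}.
$$
By Taylor's formula, \eqref{eq:models} holds with $M=[F]/\Pi$. For $f_q(x):=\|x\|^q$, we have
\begin{equation}\label{eq:power}
[f_q]\le 2\Pi,\qquad \|D^kf_q(x)\|\le C\|x\|^{q-k}\quad(x\ne0,\ 0\le k\le p+1).
\end{equation}
The first estimate follows from \cite[Theorem~6.3]{RN}. The second follows from the formula in \cite[Theorem~3.1]{RN}, whose derivation is valid for every order when $x\neq0$.

\begin{definition}
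A \emph{field} on a nonempty set $S\subseteq\R^n$ is a family $P=(P_a)_{a\in S}$ of polynomials on $\R^n$ of degree at most $p$. A function $F\in C^p(\R^n)$ \emph{interpolates} $P$ if $P_a$ is the Taylor polynomial of $F$ at $a$ for all $a\in S$. By $M(P)$ we denote the smallest $M\in[0,+\infty]$ such that
\begin{equation}\label{eq:pairwise}
P_a(x)-M\|x-a\|^q\le P_b(x)+M\|x-b\|^q\qquad(a,b\in S,\ x\in\R^n).
\end{equation}
\end{definition}

If $F$ interpolates $P$, then $[F]\ge\Pi\, M(P)$. Our goal is to find the best constant in the opposite direction:
$$
W(n):=\sup_{P:\ M(P)\le1}\ \inf\{[F]:\ F\text{ interpolates }P\},
$$
where the supremum is over all fields on all subsets of $\R^n$. When only sets of at most $N$ points are allowed, we write $W(n,N)$.

\begin{lemma}\label{lem:markov}
If a polynomial $Q$ of degree at most $p$ satisfies $|Q|\le1$ on the ball with center $x$ and radius $r$, then $\|D^kQ(x)\|\le Cr^{-k}$ for all $k$. Consequently, for any field $P$, any $a,b\in S$ and any $x\in\R^n$,
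\begin{equation}\label{eq:whitney}
\|D^k(P_a-P_b)(x)\|\le C\,M(P)\,(\|x-a\|+\|x-b\|)^{q-k}\qquad(0\le k\le p).
\end{equation}
\end{lemma}

\begin{proof}
For a unit vector $h$, the univariate polynomial $t\mapsto Q(x+trh)$ is bounded by one on $[-1,1]$. Hence its coefficients are bounded by $C$, which is the first claim. For $a\ne b$, apply it to $P_a-P_b$ with $r:=\|x-a\|+\|x-b\|$.
\end{proof}

For $x=a$, the inequalities \eqref{eq:whitney} are Whitney's compatibility conditions. Conversely, these conditions imply \eqref{eq:pairwise} up to a factor $C$, as is seen by expanding $P_a-P_b$ at $a$. Thus, up to such a factor, $W(n)$ is the best constant in Whitney's theorem.

Finally, $g$ is a standard Gaussian vector in $\R^n$, and $H_k$ is the $k$-th Hermite polynomial, so that $\Ex H_k(g_1)^2=k!$. If $\phi$ is a measurable function of polynomial growth and $\sigma>0$, then $\psi(x):=\Ex\,\phi(x+\sigma g)$ is infinitely differentiable. Differentiating the Gaussian density, we obtain, for unit $h$,
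\begin{equation}\label{eq:hermite}
D^k\psi(x)[h]^k=\sigma^{-k}\,\Ex\big[\phi(x+\sigma g)H_k(\langle g,h\rangle)\big].
\end{equation}

\section{Envelopes of Regularized Models}\label{sec:envelopes}

We start by working at the unit scale, where errors of order one are allowed. The power of the norm is then replaced with the weights
$$
\rho(x):=(1+\|x\|^2)^{q/2},\qquad \rho_a(x):=\rho(x-a),\qquad \bar\rho:=\inf_{a\in S}\rho_a.
$$
By direct computation,
\begin{equation}\label{eq:rho}
\rho(x+y)\le2^{q/2}\rho(x)\rho(y),\qquad \|D^2\rho(x)\|\le q(q-1)\rho(x).
\end{equation}

\begin{definition}
A field $Q$ on $S$ is \emph{coherent} if $|Q_a-Q_b|\le\rho_a+\rho_b$ on $\R^n$ for all $a,b\in S$. Its \emph{envelopes} are
$$
Q^-:=\sup_{a\in S}(Q_a-2\rho_a),\qquad Q^+:=\inf_{a\in S}(Q_a+2\rho_a).
$$
\end{definition}

For a coherent field and every $b\in S$, we have
\begin{equation}\label{eq:order}
Q_b-2\rho_b\le Q^-\le Q^+\le Q_b+2\rho_b.
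\end{equation}
In particular, the envelopes are finite, and $Q^+-Q^-\le4\bar\rho$.

The envelopes are not differentiable in general, so we use the second differences
$$
\Delta_h\phi(x):=\phi(x+h)+\phi(x-h)-2\phi(x).
$$
For smooth $\phi$, we have $|\Delta_h\phi(x)|\le\|h\|^2\max_{|t|\le1}\|D^2\phi(x+th)\|$. Note also that any two of the operators $\Delta_h$ commute.

\begin{lemma}\label{lem:envelopes}
There is a constant $K\ge1$, depending only on $q$, such that, for every coherent field $Q$, all $a,b\in S$ and all $\|h\|\le1$,
\begin{gather}
|\Delta_h(Q_a-Q_b)|\le K\|h\|^2(\rho_a+\rho_b),\label{eq:diffcoherent}\\
\Delta_hQ^-\ge\Delta_hQ_b-K\|h\|^2\rho_b,\qquad
\Delta_hQ^+\le\Delta_hQ_b+K\|h\|^2\rho_b.\label{eq:onesided}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{eq:rho}, each weight changes by at most a factor $C$ on a ball of radius one. Hence, Lemma~\ref{lem:markov} gives $\|D^2(Q_a-Q_b)\|\le C(\rho_a+\rho_b)$, and \eqref{eq:diffcoherent} follows. Similarly, $|\Delta_h\rho_a|\le C\|h\|^2\rho_a$.

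Fix $x$ and $0<\varepsilon\le1$, and choose $a$ such that $Q_a(x)+2\rho_a(x)\le Q^+(x)+\varepsilon$. By coherence and \eqref{eq:order}, $\rho_a(x)\le3\rho_b(x)+1\le4\rho_b(x)$. Since $Q^+\le Q_a+2\rho_a$ everywhere,
$$
\Delta_hQ^+(x)\le\Delta_h(Q_a+2\rho_a)(x)+2\varepsilon
\le\Delta_hQ_b(x)+C\|h\|^2\rho_b(x)+2\varepsilon.
$$
Letting $\varepsilon\to0$, we get the inequality for $Q^+$. The one for $Q^-$ follows by passing to $-Q$.
\end{proof}

Each envelope satisfies only one of the two bounds that we need. The next theorem finds a function between them that satisfies both.

\begin{theorem}\label{th:perron}
For every coherent field $Q$ on $S$, there is a continuous function $u:\R^n\to\R$ such that, for all $b\in S$ and all $\|h\|\le(2K)^{-1/2}$,
\begin{equation}\label{eq:perron}
|u-Q_b|\le2\rho_b,\qquad |\Delta_h(u-Q_b)|\le18K\|h\|^2\rho_b.
\end{equation}
\end{theorem}

The idea is to prescribe a lower bound for the second difference in each direction separately. We do not require these bounds to form a quadratic function of the direction. Each of them is then a scalar function, which can be regularized by taking an envelope, at no cost in the dimension.

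\begin{proof}
For $0<\|h\|\le1$, put
$$
\alpha_h:=\sup_{a\in S}\big(\Delta_hQ_a-2K\|h\|^2\rho_a\big),\qquad
\beta_h:=\inf_{a\in S}\big(\Delta_hQ_a+2K\|h\|^2\rho_a\big).
$$
By \eqref{eq:diffcoherent}, the polynomials $\Delta_hQ_a/(K\|h\|^2)$ form a coherent field. Its envelopes are $\alpha_h/(K\|h\|^2)$ and $\beta_h/(K\|h\|^2)$. Applying \eqref{eq:onesided} to such fields, we obtain, for all $b\in S$ and $0<\|h\|,\|z\|\le1$,
$$
\Delta_z\alpha_h\ge\Delta_z\Delta_hQ_b-K^2\|h\|^2\|z\|^2\rho_b,\qquad
\Delta_h\beta_z\le\Delta_h\Delta_zQ_b+K^2\|h\|^2\|z\|^2\rho_b.
$$
When we subtract these inequalities, the polynomial terms cancel. Optimizing over $b$ gives
\begin{equation}\label{eq:cancel}
\Delta_z\alpha_h-\Delta_h\beta_z\ge-2K^2\|h\|^2\|z\|^2\bar\rho.
\end{equation}
Also, optimizing over $b$ in \eqref{eq:onesided} for the field $Q$ itself, and using $\rho_b\ge\bar\rho$, we get
\begin{equation}\label{eq:strict}
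\Delta_hQ^-\ge\alpha_h+K\|h\|^2\bar\rho,\qquad \Delta_zQ^+\le\beta_z.
\end{equation}

Let $\mathcal W$ be the set of all functions $w:\R^n\to\R$ such that
$$
w\le Q^+,\qquad \Delta_hw\ge\alpha_h\quad\text{for all }0<\|h\|\le1.
$$
By \eqref{eq:order} and \eqref{eq:strict}, $Q^-\in\mathcal W$. Define $u:=\sup_{w\in\mathcal W}w$. Then $Q^-\le u\le Q^+$, which proves the first inequality in \eqref{eq:perron}. For any $w\in\mathcal W$,
$$
u(x+h)+u(x-h)\ge w(x+h)+w(x-h)\ge2w(x)+\alpha_h(x).
$$
Hence $u\in\mathcal W$. In particular, $\Delta_hu\ge\Delta_hQ_b-2K\|h\|^2\rho_b$.

Let us prove the opposite bound. Fix $z\ne0$ with $\theta:=K\|z\|^2\le\frac12$, and consider
$$
v(x):=\tfrac12\big(u(x+z)+u(x-z)-\beta_z(x)\big).
$$
Since $u\le Q^+$, we have $v\le Q^++\frac12(\Delta_zQ^+-\beta_z)\le Q^+$ by \eqref{eq:strict}. Since $\Delta_hu\ge\alpha_h$, it follows from \eqref{eq:cancel} that
$$
\Delta_hv\ge\alpha_h+\tfrac12(\Delta_z\alpha_h-\Delta_h\beta_z)\ge\alpha_h-\theta K\|h\|^2\bar\rho.
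$$
This deficit is covered by the surplus of $Q^-$ in \eqref{eq:strict}. Indeed, the function $w:=(1-\theta)v+\theta Q^-$ satisfies $w\le Q^+$ and
$$
\Delta_hw\ge\alpha_h+\big(\theta-(1-\theta)\theta\big)K\|h\|^2\bar\rho\ge\alpha_h.
$$
Thus $w\in\mathcal W$, and so $w\le u$. This means that
$$
(1-\theta)(v-u)\le\theta(u-Q^-)\le4\theta\bar\rho.
$$
As $2(v-u)=\Delta_zu-\beta_z$ and $\theta\le\frac12$, we conclude that
$$
\Delta_zu\le\beta_z+16K\|z\|^2\bar\rho\le\Delta_zQ_b+18K\|z\|^2\rho_b.
$$

It remains to verify continuity. By \eqref{eq:perron}, on each sufficiently small ball, the function $u+A\|\cdot\|^2$ is bounded and midpoint convex for some number $A$. Such a function is continuous in the interior of the ball.
\end{proof}

\section{Approximation at a Single Scale}\label{sec:scale}

Let us now obtain derivatives of higher orders. We put
\begin{equation}\label{eq:omega}
\omega_k:=n^{\max\{k-2,\,0\}/2}\qquad(k\ge0).
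\end{equation}

\begin{proposition}\label{prop:scale}
For every coherent field $Q$ on $S$, there is a function $G\in C^\infty(\R^n)$ such that
$$
\|D^k(G-Q_b)(x)\|\le C\omega_k\rho_b(x)\qquad(b\in S,\ x\in\R^n,\ 0\le k\le p+1).
$$
\end{proposition}

\begin{proof}
Let $T\phi(x):=\Ex\,\phi(x+g/\sqrt n)$. The operator $I-T$ lowers the degree of a polynomial by at least two. Hence, the operator
$$
R:=I-(I-T)^p=\sum_{j=1}^p(-1)^{j+1}\binom pjT^j
$$
preserves all polynomials of degree at most $p$. Take $u$ from Theorem~\ref{th:perron} and define $G:=Ru$. Then $G-Q_b=R\phi$, where $\phi:=u-Q_b$.

Thus, it suffices to estimate $\psi:=T^j\phi$ for $1\le j\le p$. We have $\psi(x)=\Ex\,\phi(x+\sigma g)$ with $\sigma:=\sqrt{j/n}$. By Jensen's inequality, $\Ex\rho(\sigma g)^2\le\Ex(1+jg_1^2)^q\le C$. Together with \eqref{eq:rho}, this gives
\begin{equation}\label{eq:weightmoment}
\big(\Ex\,\rho_b(x+\sigma g)^2\big)^{1/2}\le C\rho_b(x).
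\end{equation}
In particular, $|\psi|\le C\rho_b$, which is the claim for $k=0$.

Let $k\ge2$, let $h$ be a unit vector, and let $t>0$ be small. Apply \eqref{eq:hermite}, with order $k-2$, to the function $t^{-2}\Delta_{th}\phi$. By \eqref{eq:perron}, \eqref{eq:weightmoment} and the Cauchy--Schwarz inequality,
$$
\big|D^{k-2}(t^{-2}\Delta_{th}\psi)(x)[h]^{k-2}\big|\le C\sigma^{2-k}\rho_b(x)\le C\omega_k\rho_b(x).
$$
As $t\to0$, the left-hand side tends to $|D^k\psi(x)[h]^k|$.

Finally, the case $k=1$ follows from the cases $k=0$ and $k=2$, since
$$
|D\psi(x)[h]|\le|\psi(x+h)-\psi(x)|+\tfrac12\max_{0\le t\le1}\|D^2\psi(x+th)\|.\qedhere
$$
\end{proof}

For fields of constants, we recover an estimate that could also be obtained from \cite{LL}.

\begin{corollary}\label{cor:lipschitz}
For any $1$-Lipschitz function $f:\R^n\to\R$ and any $\varepsilon>0$, there is $f_\varepsilon\in C^\infty(\R^n)$ such that $|f_\varepsilon-f|\le\varepsilon$ and $\|D^kf_\varepsilon\|\le C\omega_k\varepsilon^{1-k}$ for $1\le k\le p+1$.
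\end{corollary}

\begin{proof}
For $t>0$, the constants $Q_a:=f(ta)/t$ form a coherent field on $S=\R^n$. Apply Proposition~\ref{prop:scale} with $b=x$, and put $f_\varepsilon(x):=tG(x/t)$, where $t:=\varepsilon/C$.
\end{proof}

\section{Gluing of Scales}\label{sec:gluing}

In this section, $S$ is finite and $d(x):=\dist(x,S)$. We carry out Whitney's construction with one function for each dyadic layer around $S$, rather than one for each cube. Thus, the number of overlapping pieces does not depend on the dimension.

\begin{proposition}\label{prop:gluing}
Let $P$ be a field on $S$ with $M(P)\le1$. Let $1=\lambda_0\le\dots\le\lambda_{p+1}$ satisfy $\lambda_k\lambda_l\le\lambda_{k+l}$ whenever $k+l\le p+1$. Suppose that, for each $r\in\{2^j:j\in\mathbb Z\}$, we have infinitely differentiable functions $\chi_r:\R^n\to[0,1]$ and $F_r:\R^n\setminus S\to\R$ with the following properties for $0\le k\le p+1$:
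\begin{itemize}
\item[(i)] $\chi_r=1$ where $d\le r$, $\chi_r=0$ where $d\ge2r$, and $\|D^k\chi_r\|\le C\lambda_kr^{-k}$;
\item[(ii)] if $r\le d(x)\le4r$ and $b$ is a point of $S$ nearest to $x$, then $\|D^k(F_r-P_b)(x)\|\le C\lambda_kr^{q-k}$.
\end{itemize}
Define $F(a):=P_a(a)$ for $a\in S$, and
\begin{equation}\label{eq:glue}
F:=\sum_r(\chi_{2r}-\chi_r)F_r\quad\text{on }\R^n\setminus S.
\end{equation}
Then \eqref{eq:glue} is a convex combination at each point, $F$ interpolates $P$, and $[F]\le C\lambda_p^{1-\nu}\lambda_{p+1}^{\nu}$.
\end{proposition}

\begin{proof}
By (i), the functions $\chi_{2r}-\chi_r$ are nonnegative, are supported in $\{r\le d\le4r\}$, and sum to one outside $S$. Each point lies in at most three of these supports. Therefore, for $x\notin S$ with a nearest point $b$, the Leibniz rule gives
\begin{equation}\label{eq:near}
\|D^k(F-P_b)(x)\|\le C\lambda_kd(x)^{q-k}\qquad(0\le k\le p+1).
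\end{equation}
In a neighborhood of $b\in S$, the nearest point is $b$ itself. Since $q>p$, it follows from \eqref{eq:near}, by induction on the order, that $F-P_b$ is of class $C^p$ there and that its derivatives of orders $0,\dots,p$ vanish at $b$. Hence $F$ interpolates $P$.

Let $x,y\in\R^n$ have nearest points $a,b\in S$, and let $s:=\|x-y\|$. Then $d(y)\le d(x)+s$ and $\|x-b\|\le d(x)+2s$. The forms $D^pP_a$ and $D^pP_b$ are constant, so \eqref{eq:near} and \eqref{eq:whitney} imply
\begin{equation}\label{eq:far}
\|D^pF(x)-D^pF(y)\|\le C\lambda_p(d(x)+s)^\nu.
\end{equation}

\underline{Case I}. If $s\ge d(x)/2$, then the right-hand side is at most $C\lambda_ps^\nu$, which is sufficient.

\underline{Case II}. If $s<d(x)/2$, then $d\ge d(x)/2$ on the segment $[x,y]$. By \eqref{eq:near} for $k=p+1$,
$$
\|D^pF(x)-D^pF(y)\|\le C\lambda_{p+1}d(x)^{\nu-1}s.
$$
At the same time, \eqref{eq:far} gives the bound $C\lambda_pd(x)^\nu$. The geometric mean of these two bounds, with weights $\nu$ and $1-\nu$, equals $C\lambda_p^{1-\nu}\lambda_{p+1}^\nu s^\nu$.
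\end{proof}

\section{Smoothness Parameter of Whitney Extension}\label{sec:main}

We begin with the lower bound. It comes from two sets that are far apart but can hardly be distinguished by a smooth function.

\begin{lemma}\label{lem:orbits}
Let $m:=p+1$ and $c_0:=1-\cos(\pi/m)$, and let $\ell\ge1$ be an integer with $\ell m\le n$. There are sets $A,B\subset\R^n$, each of at most $m^{\ell m}$ points, such that $\dist(A,\operatorname{conv}B)\ge c_0$ and, for all $F\in C^p(\R^n)$,
\begin{equation}\label{eq:orbits}
\min_AF-\max_BF\le C\,\ell^{\,1-q/2}\,[F].
\end{equation}
\end{lemma}

\begin{proof}
Define $\xi,\eta\in\R^m$ by
$$
\xi_j:=\cos\frac{2\pi j}m,\qquad \eta_j:=\cos\frac{2\pi j+\pi}m\qquad(0\le j\le p).
$$
For an integer $0\le s\le p$, the sum $\sum_j\cos^s(\theta+2\pi j/m)$ does not depend on $\theta$. Indeed, the summation annihilates all nonconstant harmonics of degree less than $m$. Hence $\xi$ and $\eta$ have the same first $p$ power sums, and every symmetric polynomial of degree at most $p$ takes the same value at $t\xi$ and $t\eta$ for any $t$.

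Put $t:=\ell^{-1/2}$. For $0\le i\le\ell$, let $z_i\in\R^n$ consist of $i$ blocks $t\xi$, followed by $\ell-i$ blocks $t\eta$ and by zeros. Let $A$ and $B$ be the orbits of $z_\ell$ and $z_0$ under permutations of the first $\ell m$ coordinates. Each of these coordinates takes at most $m$ values, which bounds the sizes of the orbits. Every point of $A$ has $\ell$ of them equal to $t$, while on $\operatorname{conv}B$ all of them are at most $t\cos(\pi/m)$. Therefore, $\dist(A,\operatorname{conv}B)\ge\sqrt\ell\,t\,c_0=c_0$.

Let $\bar F$ be the average of $F$ over the same permutations. Then $[\bar F]\le[F]$, and the left-hand side of \eqref{eq:orbits} is at most $\bar F(z_\ell)-\bar F(z_0)$. The points $z_{i-1}$ and $z_i$ differ only in the $i$-th block. As a function of this block, $\bar F$ is symmetric. Its Taylor polynomial at zero is then also symmetric, and takes the same value at $t\xi$ and $t\eta$. By \eqref{eq:models},
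$$
|\bar F(z_i)-\bar F(z_{i-1})|\le\frac{2[F]}\Pi\,(t\sqrt m)^q.
$$
Summing over $i=1,\dots,\ell$, we obtain \eqref{eq:orbits}.
\end{proof}

\begin{theorem}\label{th:lower}
For all $n\ge1$ and $N\ge2$,
$$
W(n,N)\ge c\,\min\{n,\ln N\}^{(q-2)/2}.
$$
In particular, $W(n)\ge c\,n^{(q-2)/2}$.
\end{theorem}

\begin{proof}
Let $\ell$ be the largest integer with $\ell m\le n$ and $2m^{\ell m}\le N$. If $\ell=0$, then $\min\{n,\ln N\}\le C$. In this case, it suffices to note that $W(n,N)\ge\Pi$, as is seen from any two-point field with $M(P)=1$.

If $\ell\ge1$, then $\ell\ge c\min\{n,\ln N\}$. Take $A$ and $B$ from Lemma~\ref{lem:orbits}. Put $P_a:=(c_0/2)^q$ for $a\in A$ and $P_b:=0$ for $b\in B$. For any $x$, one of the distances $\|x-a\|$, $\|x-b\|$ is at least $c_0/2$. Hence $M(P)\le1$. By \eqref{eq:orbits}, every interpolating function satisfies $[F]\ge c\,\ell^{(q-2)/2}$.
\end{proof}

We are ready to prove that this lower bound has the right order.

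\begin{theorem}\label{th:main}
For any integer $p\ge2$ and any $\nu\in\,]0,1]$, there are constants $c,C>0$ such that
$$
c\,n^{(p+\nu-2)/2}\ \le\ W(n)\ \le\ C\,n^{(p+\nu-2)/2}\qquad\text{for all }n\ge1.
$$
\end{theorem}

\begin{proof}
It remains to prove the upper bound. Let $P$ be a field on $S$ with $M(P)\le1$.

First, assume that $S$ is finite. We apply Proposition~\ref{prop:gluing} with $\lambda_k:=\omega_k$. By \eqref{eq:omega}, these numbers satisfy $\omega_k\omega_l\le\omega_{k+l}$. Since $p\ge2$, we also have
$$
\omega_p^{1-\nu}\omega_{p+1}^\nu=n^{(q-2)/2}.
$$

Fix $r>0$. The polynomials $Q_{a/r}(x):=r^{-q}P_a(rx)$ form a coherent field on $r^{-1}S$. Take $G$ from Proposition~\ref{prop:scale} and put $F_r(x):=r^qG(x/r)$. Then
$$
\|D^k(F_r-P_b)(x)\|\le C\omega_kr^{q-k}\rho\Big(\frac{x-b}r\Big),
$$
which implies (ii).

To obtain (i), apply Corollary~\ref{cor:lipschitz} to $f:=d$ with $\varepsilon:=r/4$. Put $\chi_r:=\zeta(d_\varepsilon/r)$, where $\zeta:\R\to[0,1]$ is a fixed smooth function equal to one on $]-\infty,5/4]$ and to zero on $[7/4,+\infty[$. By the chain rule, $\|D^k\chi_r\|$ is bounded by a sum of terms $Cr^{-k}\omega_{k_1}\cdots\omega_{k_j}$ with $k_1+\dots+k_j=k$. Each of them is at most $C\omega_kr^{-k}$. This proves the theorem for finite sets.

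Now let $S$ be arbitrary. Choose finite sets $S_1\subseteq S_2\subseteq\dots\subseteq S$ with a dense union, and interpolate $P$ on $S_i$ by a function $F^{(i)}$ with $[F^{(i)}]\le Cn^{(q-2)/2}$. All these functions have the same Taylor polynomial at a point of $S_1$. By the Arzel\`a--Ascoli theorem, a subsequence converges locally uniformly, together with the derivatives up to order $p$. The limit $F$ satisfies the same bound and interpolates $P$ on $\bigcup_iS_i$. By \eqref{eq:whitney}, the maps $a\mapsto D^kP_a(a)$ are continuous on $S$. Hence $F$ interpolates $P$ on the whole of $S$.
\end{proof}

The same exponent gives the price of smoothing a nonsmooth function for use in a tensor method. By Corollary~\ref{cor:lipschitz}, every $1$-Lipschitz function has a uniform $\varepsilon$-approximation with
$$
[f_\varepsilon]\le C\,n^{(q-2)/2}\varepsilon^{1-q}.
$$
For $n\ge p+1$, this order cannot be improved even for convex functions. Indeed, let $s:=3\varepsilon/c_0$, and let $f$ be the distance to $s\operatorname{conv}B$. If $|F-f|\le\varepsilon$, then \eqref{eq:orbits}, applied to $x\mapsto F(sx)/s$ with $\ell:=\lfloor n/m\rfloor$, gives $[F]\ge c\,n^{(q-2)/2}\varepsilon^{1-q}$.

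\section{Finite Fields and Worst-Case Analysis}\label{sec:finite}

In optimization, the number of points is often much smaller than the dimension. In this case, a good interpolating function can be obtained simply by averaging the upper models.

\begin{theorem}\label{th:finite}
Let $P$ be a field on a set $S\subset\R^n$ of $N$ points, let $M>0$ satisfy $M(P)\le M$, and let $\gamma:=\min\{n,1+\ln N\}^{1/2}$. Then $P$ is interpolated by a function $F$ such that
$$
[F]\le C\gamma^qM,\qquad F(x)\ge\min_{a\in S}\big(P_a(x)+M\|x-a\|^q\big)\quad(x\in\R^n).
$$
If the last requirement is dropped, then $F$ can be chosen to depend linearly on $P$.
\end{theorem}

\begin{proof}
We may assume that $M=1$. Let $\pr(y)$ be the point of $S$ nearest to $y$, with ties broken in a fixed order. Put
$$
Z:=\max_{a,b\in S,\ a\ne b}\frac{\langle g,a-b\rangle}{\|a-b\|}
$$
(and $Z:=0$ if $N=1$). Then $0\le Z\le\|g\|$, and $\mathbf P(Z>t)\le N^2e^{-t^2/2}$ for $t>0$. Hence $\Ex Z^s\le C\gamma^s$ for $0<s\le2q$. Fix $r>0$ and let $\sigma:=\kappa r/\gamma$, where the constant $\kappa>0$ is chosen so that $\Ex(1+2\kappa Z/\gamma)^2\le2$. It can be taken to depend only on $q$.

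Let $a:=\pr(x+\sigma g)$, and let $b$ be a point nearest to $x$. Expanding the inequality $\|x+\sigma g-a\|^2\le\|x+\sigma g-b\|^2$, we get
$$
\|x-a\|^2-\|x-b\|^2\le2\sigma\langle g,a-b\rangle\le2\sigma Z(\|x-a\|+\|x-b\|).
$$
Therefore,
\begin{equation}\label{eq:random}
d(x)\le\|x-\pr(x+\sigma g)\|\le d(x)+2\sigma Z.
\end{equation}

For a family of functions $\phi=(\phi_a)_{a\in S}$, define
$$
\mathcal L\phi(x):=\sum_{a\in S}\mathbf P\big(\pr(x+\sigma g)=a\big)\,\phi_a(x).
$$
The weights in this sum are smooth, and their derivatives are given by \eqref{eq:hermite}. Wherever all $\phi_a$ are smooth, the Leibniz rule and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:average}
\|D^k\mathcal L\phi(x)\|\le C\sum_{j=0}^k\sigma^{j-k}\Big(\Ex\,\|(D^j\phi_{\pr(x+\sigma g)})(x)\|^2\Big)^{1/2}.
\end{equation}

Let us verify the assumptions of Proposition~\ref{prop:gluing} with $\lambda_k:=\gamma^k$. Put $\Omega_a:=P_a+\|\cdot-a\|^q$ and $F_r:=\mathcal L\Omega$. Let $r\le d(x)\le4r$, and let $\phi_a:=\Omega_a-P_b$, so that $F_r-P_b=\mathcal L\phi$. By \eqref{eq:whitney}, \eqref{eq:power} and \eqref{eq:random}, for $a=\pr(x+\sigma g)$ we have
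$$
\|D^j\phi_a(x)\|\le C(r+\sigma Z)^{q-j}\quad(j\le p),\qquad
\|D^{p+1}\phi_a(x)\|\le C\|x-a\|^{\nu-1}\le Cr^{\nu-1}.
$$
Substituting these bounds into \eqref{eq:average}, we obtain (ii).

For (i), take $\phi_a:=r^{-2}\|\cdot-a\|^2$ and $\delta:=\mathcal L\phi$. By \eqref{eq:random}, we have $\delta\le2$ where $d\le r$, and $\delta\ge4$ where $d\ge2r$. By \eqref{eq:average}, $\|D^k\delta\|\le C\gamma^kr^{-k}$ where $d\le2r$. Thus, we can take $\chi_r:=\zeta(\delta)$, where $\zeta:\R\to[0,1]$ is a fixed smooth function equal to one on $]-\infty,2]$ and to zero on $[4,+\infty[$.

Proposition~\ref{prop:gluing} now gives an interpolating function with $[F]\le C\gamma^q$. At every point, $F$ is a convex combination of the functions $\Omega_a$, with weights that do not depend on $P$. This proves the lower estimate for $F$. If we use $P_a$ instead of $\Omega_a$, the same proof applies, and the construction becomes linear.
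\end{proof}

Let us explain what this means for optimization. Consider a deterministic method that chooses each point $x_i$ on the basis of the previous answers and receives a polynomial $P_i$ of degree at most $p$. We call a sequence $(x_i,P_i)_{i=1}^N$, consistent with the rules of the method, a \emph{formal run} with parameters $M,\Delta>0$ if, for all $i$, $j$ and $x$,
$$
\max\big\{P_j(x)-M\|x-x_j\|^q,\ P_1(x_1)-\Delta\big\}\le P_i(x)+M\|x-x_i\|^q.
$$
No underlying function is assumed to exist. Denote by $\mathcal F(L,\Delta)$ the class of functions $F$ with $[F]\le L$ and $F(x_1)-\inf F\le\Delta$.

\begin{corollary}\label{cor:runs}
Every run on a function from $\mathcal F(\Pi M,\Delta)$ is a formal run with parameters $M,\Delta$. Conversely, every formal run of length $N$ with these parameters is the run of the method on some function from $\mathcal F\big(CM(1+\ln N)^{q/2},\Delta\big)$.
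\end{corollary}

\begin{proof}
The first claim follows from \eqref{eq:models}. For the second, note that $x_i=x_j$ implies $P_i=P_j$, because $q>p$. Thus, the run defines a field. The function given by Theorem~\ref{th:finite} interpolates it and is bounded below by $P_1(x_1)-\Delta$. By induction, the method generates the same points on this function.
\end{proof}

Consequently, a lower complexity bound can be proved by specifying only the answers of the oracle. In the other direction, any guarantee on the first $N$ answers that holds on $\mathcal F(L,\Delta)$ is already a consequence of the model inequalities with $M=cL(1+\ln N)^{-q/2}$.

One might hope to remove the logarithm by adding inequalities that involve three or more points. Our last result shows that this is impossible. For nonconvex functions with Lipschitz Hessian, this phenomenon is implicit in the example of Wells \cite{Wells}.

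\begin{corollary}\label{cor:noconditions}
For any integer $k\ge2$ and any $\Lambda>0$, there is a finite field, in some dimension, with the following properties. Its restriction to any $k$ points is interpolated by a convex function with $[F]\le1$. At the same time, every function that interpolates the whole field, convex or not, satisfies $[F]\ge\Lambda$.
\end{corollary}

\begin{proof}
Take $n$ large, and let $P$ be the field from the proof of Theorem~\ref{th:lower} with $\ell:=\lfloor n/m\rfloor$. By Theorem~\ref{th:finite}, its restriction to any set $J$ of $k$ points is interpolated by a function $F_J$ with $[F_J]\le L:=C(1+\ln k)^{q/2}$.

By Taylor's formula at the origin, $D^2F_J(x)$ is a polynomial of degree at most $p-2$, up to an error of norm at most $L\|x\|^{q-2}$. There are finitely many sets $J$, and $p-2<q-2$. Hence, for some $\mu>0$, all $J$ and all $x$,
$$
\|D^2F_J(x)\|\le\mu+2L\|x\|^{q-2}.
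$$
Put $\Phi(x):=\frac\mu2\|x\|^2+L\|x\|^q$. Then $D^2\Phi(x)[h]^2\ge(\mu+qL\|x\|^{q-2})\|h\|^2$, so each $F_J+\Phi$ is convex. Since $p\ge2$, the quadratic term does not affect the smoothness parameter, and $[\Phi]\le2\Pi L$ by \eqref{eq:power}.

Add to each $P_a$ the Taylor polynomial of $\Phi$ at $a$. On $J$, the new field is interpolated by $F_J+\Phi$, whose parameter is at most $(1+2\Pi)L$. If $F$ interpolates the whole new field, then $F-\Phi$ interpolates $P$, and therefore $[F]\ge c\,n^{(q-2)/2}-2\Pi L$. It remains to divide the field by $(1+2\Pi)L$ and to choose $n$ sufficiently large.
\end{proof}

\section{Conclusions}

We have shown that the constant in Whitney's extension theorem, for functions with $\nu$-H\"older continuous derivative of order $p\ge2$, grows exactly as $n^{(p+\nu-2)/2}$. For finite data, regularized Taylor models describe this class up to a power of the logarithm of the number of points. No conditions on a bounded number of points describe it up to a constant factor.

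Several questions are not answered here. When the dimension is unrestricted, our bounds for $N$ points are of orders $(\ln N)^{(p+\nu-2)/2}$ and $(\ln N)^{(p+\nu)/2}$, so they differ by one logarithm. The extension of optimal order in Theorem~\ref{th:main} is nonlinear, and we do not know whether a linear one can be as good. Finally, our upper bounds do not preserve convexity. It would be very interesting to find an analogue of Corollary~\ref{cor:runs} for convex functions.

\end{document}
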